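\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{app}{Application}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\NNN}{\mathcal N}
\newcommand{\RRR}{\mathcal R}
\newcommand{\UUU}{\mathcal U}
\newcommand{\VVV}{\mathcal V}
\newcommand{\TG}{T{\mathcal G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
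\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\GL}{GL}

\title[Unipotent subgroups of the affine Cremona group]
{Unipotent Subgroups under Automorphisms of the Affine Cremona Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\theta$ be an abstract automorphism of the affine Cremona group $\GGG_n$, $n\geq 3$, that fixes a torus $T$ of dimension at least $n-2$. We show that $\theta$ is an isomorphism of ind-groups on every unipotent ind-subgroup normalized by $T$. This removes the fixed point hypothesis from a theorem of \name{Stampfli}. If the subgroup has an orbit of dimension at least two, any non-trivial torus suffices. The bound $n-2$ is optimal for every $n\geq 3$: we construct automorphisms that fix all tame elements and send a subgroup $\CC^+$, centralized by a diagonal torus of dimension $n-3$, to a group that is not an ind-subgroup. In particular, automorphisms of $\GGG_n$ need not preserve algebraic subgroups.
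\end{abstract}

\maketitle
\setcounter{subsection}{-1}
\renewcommand{\thesubsection}{\arabic{subsection}}

\subsection{Introduction}

Let $\GGG_n=\Aut(\AA^n)$ be the group of polynomial automorphisms of complex affine $n$-space, and let $\TG_n$ be the tame subgroup, generated by the affine and the triangular automorphisms. The filtration by degree makes $\GGG_n$ an ind-group. \name{Hanspeter Kraft} and \name{Immanuel Stampfli} \cite{KS} showed that any abstract automorphism of $\GGG_n$ becomes the identity on $\TG_n$ after composition with an inner automorphism and a field automorphism. For $n=2$, where $\TG_2=\GGG_2$, this is due to \name{Julie D\'eserti} \cite{De}. We study the effect of an abstract automorphism on unipotent subgroups, tame or not. The terminology is that of \cite{St}.

\begin{defn}
An \emph{algebraic subgroup} of an ind-group $\GGG=\varinjlim G_i$ is a closed subgroup lying in some $G_i$. An \emph{ind-subgroup} is a subgroup with an ind-group structure whose filter sets are closed subvarieties of suitable $G_i$. It is \emph{unipotent} if its filter sets can be chosen to be unipotent algebraic subgroups.
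\end{defn}

Our starting point is the main result of \cite{St}.

\begin{thm}[\name{Stampfli}]\label{old.thm}
Suppose that an abstract automorphism $\theta$ of an ind-group fixes a closed torus $T$ pointwise, and that $T$ normalizes a unipotent ind-subgroup $\UUU$. If $T$ centralizes no non-trivial element of $\UUU$, then $\theta$ restricts to an isomorphism of ind-groups from $\UUU$ onto a unipotent ind-subgroup.
\end{thm}

The strongest later result in this direction that we know of is due to \name{Andriy Regeta} and \name{Immanuel van Santen} \cite{RvS}, who build on \cite{CRX}. They prove that an abstract isomorphism between automorphism groups of irreducible affine varieties preserves unipotent \emph{elements}, and they treat root subgroups for spherical varieties. This does not determine the image of a general subgroup $\CC^+$ that commutes with $T$. In an arbitrary ind-group the fixed point hypothesis of Theorem~\ref{old.thm} is needed, as $T\times\CC^+$ shows. For $\GGG_n$ we determine the dimensions of $T$ for which it can be dropped.

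\begin{mthm}
Let $n\geq 3$.
\begin{enumerate}
\item Let $\theta$ be an abstract automorphism of $\GGG_n$ whose restriction to a non-trivial closed torus $T$ is a morphism, for instance the identity. Let $\UUU$ be a unipotent ind-subgroup normalized by $T$. Assume that
\begin{enumerate}
\item $\dim T\geq n-2$, or
\item $\UUU$ has an orbit of dimension at least two in $\AA^n$.
\end{enumerate}
Then $\theta$ restricts to an isomorphism of ind-groups from $\UUU$ onto a unipotent ind-subgroup of $\GGG_n$.
\item There are a diagonal torus $T\subseteq\TG_n$ of dimension $n-3$ and an infinite-dimensional commutative unipotent ind-subgroup $\VVV\subseteq\GGG_n$ centralized by $T$, such that every abstract automorphism of $\VVV$ extends to an automorphism $\theta$ of $\GGG_n$ that is the identity on $\TG_n$. For every algebraic subgroup $U\simeq\CC^+$ of $\VVV$ there is such a $\theta$ for which $\theta(U)$ is not an ind-subgroup.
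\end{enumerate}
\end{mthm}

Part (2) applies equally to the subtori of $T$. So in $\GGG_n$, \emph{the fixed point hypothesis of Theorem~\ref{old.thm} is superfluous for all tori of dimension $d$ if and only if $d\geq n-2$}. The torus in (1) is not assumed to be linearizable. The introduction of \cite{St} raises the possibility that every automorphism of $\GGG_n$ preserves the algebraic subgroups. By (2) this fails for all $n\geq3$, and the theorem of \cite{RvS} does not extend from unipotent elements to unipotent algebraic subgroups.

For (2) we split $\GGG_n$ as an amalgam over a diagonal group. One factor is the normalizer of the group of \emph{modifications} $\exp(hD)$, $h\in\ker D$, of an explicit locally nilpotent derivation $D$. In dimension three, groups of modifications are the only source of exceptions.

\begin{app}
Let $\theta$ be an abstract automorphism of $\GGG_3$ that fixes $\TG_3$ pointwise, and let $H\subseteq\GGG_3$ be a connected algebraic subgroup. Then $\theta$ maps $H$ isomorphically onto an algebraic subgroup, except possibly if $H$ consists of modifications $\exp(hD)$ for one locally nilpotent derivation $D$ whose kernel contains no coordinate. Such exceptions occur.
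\end{app}

Several ideas in the proof of (2) have precedents. The derivation comes from \name{Gene Freudenburg}'s local slice construction \cite{Fr}. Estimating degrees by differential forms follows \name{Shigeru Kuroda}'s treatment \cite{Ku} of the \name{Shestakov--Umirbaev} inequality, and Proposition~\ref{key.prop} is modelled on the rigidity of conic bundles with large discriminant \cite{Sa}. Lemma~\ref{tree.lem} is a version of \name{Dunwoody}'s structure tree \cite{DD}, phrased with projections as in \cite{BBF}. The automorphisms resemble those of $\GL_2(k[t])$ found by \name{Irving Reiner} \cite{Re}. For birational Cremona groups, free product quotients and splittings were obtained from the \name{Sarkisov} program in \cite{BLZ} and \cite{Zi}; the latter paper uses them to construct new automorphisms.

\begin{rem}
The proof of (1) under assumption (b) works unchanged for $\Aut(X)$, where $X$ is any irreducible complex affine variety.
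\end{rem}

\subsection{Proof of the first part of the Main Theorem}

Let $A$ be the coordinate ring of $\AA^n$. We identify $\GGG_n$ with $\Aut_\CC(A)$ by $gf=f\circ g^{-1}$, and we write LND for a non-zero locally nilpotent derivation. The following facts about an LND $D$ of $A$ are in \cite[Chapters~1 and~2]{Fr}.

The kernel of $D$ has transcendence degree $n-1$, is algebraically closed in $A$, and contains all factors of its non-zero elements. If $f$ divides $Df$, then $Df=0$. There is $s\in A$ with $Ds\neq0=D^2s$. For $t=s/Ds$ the polynomial ring $\Frac(\ker D)[t]$ is a localization of $A$, on which $D=\partial/\partial t$; the degree in $t$ is denoted by $\deg_D$. We can write $D=hE$, where $h\in\ker D$ and $E$ is an LND that is \emph{irreducible}, i.e.\ $E(A)$ lies in no proper principal ideal. The factor $h$ is unique up to a scalar.

Two LNDs are \emph{equivalent} if they have the same kernel; otherwise neither kernel contains the other. We also use that a subalgebra of transcendence degree one which is algebraically closed in $A$ is a polynomial ring \cite{Za}.

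Given a torus $T$, eigenvectors of $T$ are called \emph{homogeneous}. If $D$ has weight zero, we can choose $s$ homogeneous, and then $t$ is invariant. Hence
\begin{equation}\label{faithful.eq}
\text{$T$ acts faithfully on the kernel of every LND of weight zero.}
\end{equation}

Fix an abstract automorphism $\theta$ of $\GGG_n$. A connected algebraic subgroup $H$ is \emph{regular} if $\theta|_H\colon H\to\GGG_n$ is a morphism. In this case $\theta$ maps $H$ isomorphically onto an algebraic subgroup. An LND $D$ is \emph{regular} if $\exp(\CC D)$ is. The first lemma contains the mechanism behind Theorem~\ref{old.thm}.

\begin{lem}\label{basic.lem}
Conjugates and connected algebraic subgroups of regular groups are regular. An algebraic subgroup generated by regular subgroups is regular. An LND that is homogeneous of non-zero weight for a regular torus $T$ is regular.
\end{lem}

\begin{proof}
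The first claim is clear. If $H$ is generated by regular subgroups, then it is a finite product $H_1\cdots H_k$ of such subgroups \cite[7.5]{Hu}. So the graph of $\theta|_H$ is a constructible subgroup of $H\times\GGG_n$ inside a filter set, hence an algebraic group. Its projection to $H$ is a bijective homomorphism and therefore an isomorphism. Finally, if $D$ has non-zero weight, then $T\ltimes\exp(\CC D)$ is generated by conjugates of $T$.
\end{proof}

In particular, in the Lie algebra of a unipotent algebraic subgroup, the regular elements together with $0$ form a linear subspace.

\begin{lem}\label{graph.lem}
Let $D,E$ be commuting inequivalent LNDs. If there is $b\in\ker E$ such that $Db\neq0$ and $bE$ is regular, then $D$ is regular.
\end{lem}

\begin{proof}
Let $\Sigma$ consist of $\exp(bE)$ and of all $\exp(hD)$ with $h\in\ker D$. We claim that $\Sigma$ has trivial centralizer. An element $g$ of the centralizer commutes with all $hD$. So it fixes $\ker D$ pointwise and sends $t$ to $t+c$ with $c\in\Frac(\ker D)$ (compare \cite{RvS}). It also commutes with $bE$ and with $[D,bE]=(Db)E$, so it fixes $Db/b$. This is a non-constant rational function of $t$, whence $c=0$ and $g=\id$.

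Put $u_c=\exp(cD)$ for $c\in\CC$. The conjugates of $\exp(\CC bE)$ by the $u_c$ generate the vector group $\exp(WE)$, where $W$ is spanned by the $D^kb$. This group is regular by Lemma~\ref{basic.lem}. Thus $c\mapsto\theta(u_cvu_c^{-1})$ is a morphism for every $v\in\Sigma$, and
\[
\{\,(c,g)\in\CC\times\GGG_n \mid g\,\theta(v)\,g^{-1}=\theta(u_cvu_c^{-1})\text{ for all }v\in\Sigma\,\}
\]
is closed. Since $\theta(\Sigma)$ has trivial centralizer, this set is the graph of $c\mapsto\theta(u_c)$.

As $\CC$ is uncountable, some filter set contains $\theta(u_c)$ for infinitely many $c$. These $c$ form a constructible, hence cofinite, subset of $\CC$, and every complex number is a sum of two of them. So the graph lies in a filter set. It is then an algebraic group that projects bijectively, hence isomorphically, onto $\CC^+$.
\end{proof}

\begin{lem}\label{pair.lem}
Let $D,E$ be commuting inequivalent LNDs.
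\begin{enumerate}
\item If $E$ is homogeneous for a non-trivial regular torus, then $D$ is regular.
\item If $D$ is regular, then $hE$ is regular for all non-zero $h\in\ker E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a homogeneous $b\in\ker E$ with $Db\neq0$. If $bE$ has weight zero, then \eqref{faithful.eq} lets us multiply $b$ by a homogeneous element of $\ker E$ of non-zero weight. The product is still not in $\ker D$. So we may assume that $bE$ has non-zero weight, and Lemmas~\ref{basic.lem} and~\ref{graph.lem} apply.

(2) For $h\in\ker E$, the derivations $D$ and $hE$ lie in the Lie algebra of a unipotent algebraic group $\exp(\CC D)\ltimes\exp(WE)$. Choose $b_0\in\ker E$ with $D^2b_0\neq0$ and put $b=Db_0$. Conjugation by $\exp(b_0E)$ sends $D$ to $D-bE$. So $D-bE$ is regular, and hence so is $bE$. Lemma~\ref{graph.lem}, applied to $D+hE$ and $E$, shows that $D+hE$ is regular. Therefore $hE$ is regular.
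\end{proof}

The bound $n-2$ enters through the next result.

\begin{prop}\label{partner.prop}
Let $T\subseteq\GGG_n$ be a closed torus of dimension $n-2$ with $A^T\neq\CC$. Let $D=hE$ be an LND of weight zero, with $E$ irreducible. Then $E$ is homogeneous and commutes with an inequivalent LND.
\end{prop}

\begin{proof}
Homogeneity follows from the uniqueness of $h$. Put $B=\ker E$. It suffices to find algebraically independent $w_1,\dots,w_{n-2}\in B$ such that, for $K=\CC(w_1,\dots,w_{n-2})$ and suitable $P,Q$,
\begin{equation}\label{goal.eq}
KA=K[P,Q],\qquad EP=0,\qquad EQ\in K^*.
\end{equation}
Indeed, some $K^*$-multiple of $\partial/\partial P$ then preserves $A$ and is the required LND.

The torus has a fixed point $o$ \cite{BB}. Choose homogeneous $x_1,\dots,x_n\in A$ forming a regular system of parameters at $o$. Factors of homogeneous elements are homogeneous, so we may take the $x_i$ irreducible. Let $\chi_i$ be their weights. The ring $A$ embeds into $\CC[[x_1,\dots,x_n]]$, so the $\chi_i$ generate the character group, and
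\[
\Lambda=\{\,m\in\RR^n \mid \textstyle\sum_i m_i\chi_i=0\,\}
\]
is a plane. If $Dx_i\neq0$, then $x_i$ does not divide $Dx_i$ in $A$, and hence not in the power series ring. So the series $Dx_i$ contains a monomial of weight $\chi_i$ that does not involve $x_i$. This gives:
\begin{equation}\label{root.eq}
\text{if $Dx_i\neq0$, then some $m\in\Lambda$ has $m_i=-1$ and $m_j\geq0$ for all $j\neq i$.}
\end{equation}
By the slice theorem \cite{Lu}, $\dim A^T$ is the dimension of the cone $\Lambda\cap\RR_{\geq0}^n$. So it is $1$ or $2$.

\smallskip
\emph{Case 1: $\dim A^T=1$.} A torus action on $\AA^n$ with one-dimensional quotient is linearizable \cite[Chapter~VI]{KSch}. So we may take the $x_i$ to be coordinates. Then $A^T=\CC[\sigma]$ for a monomial $\sigma=x^{m^0}$, and $D\sigma$ is a constant.

If $D\sigma\neq0$, then $h\in\CC^*$ and $A=B[\sigma]$. Thus $\sigma$ is irreducible, hence one of the $x_i$, and $B\simeq A/(\sigma)$ is a polynomial ring. This gives \eqref{goal.eq} with $Q=\sigma$.

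If $D\sigma=0$, then $Dx_i\neq0$ implies $m^0_i=0$. For these indices $i$, the linear forms $m\mapsto m_i$ factor through the line $\Lambda/\RR m^0$. By \eqref{root.eq} they are non-zero and none is a positive multiple of another, so there are at most two of them. Hence $B$ contains $n-2$ of the coordinates, which we take as the $w_j$. By \name{Rentschler}'s theorem \cite[Chapter~4]{Fr}, an LND of a polynomial ring in two variables over a field of characteristic zero has the form $f(P)\,\partial/\partial Q$ in suitable variables $P,Q$. Since $E$ is irreducible, $f\in K^*$, and \eqref{goal.eq} holds.

\smallskip
\emph{Case 2: $\dim A^T=2$.} The forms $m\mapsto m_i$ generate a strictly convex two-dimensional cone in $\Lambda^*$. After renumbering, the last two forms generate it. By \eqref{root.eq}, $w_j:=x_j$ lies in $B$ for $j\leq n-2$. The weights $\chi_1,\dots,\chi_{n-2}$ are linearly independent, so their common kernel $\Gamma\subseteq T$ is finite.

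We first determine $B$. The kernel $B^T$ of $D$ on $A^T$ has transcendence degree at least one. The field $\Frac(B)^T$ has transcendence degree at most one, because the $w_j$ are algebraically independent over it. Since $B^T$ is algebraically closed in the normal ring $A$, we get $B^T=\CC[\sigma]$ and $\Frac(B)^T=\CC(\sigma)$, where we may assume $\sigma(o)=0$.

A homogeneous element that does not vanish at $o$ has weight zero. So, up to scalars, the homogeneous irreducible elements of $B$ that do not vanish at $o$ are exactly the $\sigma-c$ with $c\neq0$. The remaining homogeneous irreducible elements include the $w_j$, and $\sigma$ is a monomial in them. A Laurent monomial of weight zero in these remaining elements lies in $\CC(\sigma)$, so by unique factorization it is a scalar times a power of $\sigma$. Counting ranks, there are exactly $n-1$ of them, say $w_1,\dots,w_{n-2},P$. Thus $B=\CC[w_1,\dots,w_{n-2},P]$, and $P$ divides $\sigma$.

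Let $A'$ and $B'$ be obtained by inverting the $w_j$. Among the homogeneous $Q\in A'$ with $0\neq EQ\in B'$, choose one for which $EQ$ has the fewest prime factors in $B'$, counted with multiplicity. Suppose that $EQ$ has a prime factor $p$. We may assume that $p=P$ or $p=\sigma-c$ with $c\neq0$.

As $E$ is irreducible, it induces an LND of the domain $A'/pA'$. Its kernel has transcendence degree $n-2$ and contains $\CC[w_1,\dots,w_{n-2}]$ and the classes of $P$ and $Q$. So these classes are algebraic over $K$. Since $K^T=\CC$, an invariant element that is algebraic over $K$ is a constant. There are three possibilities.
\begin{itemize}
\item If $p=\sigma-c$, then $P$ is a unit modulo $p$. By \eqref{faithful.eq} and the finiteness of $\Gamma$, some monomial $\mu=P^kw^a$ with $k\geq0$, $a\in\ZZ^{n-2}$ has the same weight as $Q$. Then $Q$ is congruent to a scalar multiple of $\mu$.
\item If $p=P$ and $\Gamma$ fixes $Q$, the same holds with $\mu=w^a$.
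\item If $p=P$ and $\Gamma$ does not fix $Q$, then $Q^{|\Gamma|}\equiv c'w^a$ for some $c'\in\CC$ and some $a$. By \eqref{faithful.eq}, $\Gamma$ does not fix $P$ either. The fixed locus of $\Gamma$ is smooth at $o$, and the invariant forms $dw_j$ are non-zero on its tangent space. So it contains a point where no $w_j$ vanishes. Both $P$ and $Q$ vanish at this point. Hence $c'=0$ and $Q\equiv0$.
\end{itemize}
In each case there is $b\in B'$ such that $(Q-b)/p$ is a homogeneous element of $A'$. This contradicts the choice of $Q$. So $EQ$ is a unit of $B'$, which gives $A'=B'[Q]$ and \eqref{goal.eq}.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
Write $\UUU=\varinjlim U_i$ with $U_i$ unipotent algebraic. Since $\CC$ is uncountable, the conjugation morphism sends $T\times U_i$ into a single $U_j$. Replacing $U_i$ by the group generated by its $T$-conjugates, we may assume that $T$ normalizes each $U_i$. It suffices to prove that $U=U_i$ is regular for large $i$.

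Assume (b), so that $U$ has an orbit of dimension at least two. Let $E\neq0$ be a homogeneous central element of $\Lie U$. The elements of $\Lie U$ that vanish on $\ker E$ form a proper subspace, as otherwise all orbits would have dimension at most one. All other elements are regular by Lemma~\ref{pair.lem}(1), and they span $\Lie U$. So $U$ is regular.

Assume (a). By Lemma~\ref{basic.lem} it is enough to show that every LND $D$ of weight zero is regular. For this we may shrink $T$ so that $\dim T=n-2\geq1$. If $A^T\neq\CC$, then Proposition~\ref{partner.prop} and the two parts of Lemma~\ref{pair.lem} show that $D=hE$ is regular.

If $A^T=\CC$, then $T$ is diagonal in suitable coordinates $x_1,\dots,x_n$, by \cite{BB} and \cite{Lu}. The weight spaces of $A$ are finite-dimensional. So the centralizer of $T$ is an algebraic group, and it contains the full diagonal torus $T_n$. In this group, $\exp(\CC D)$ is conjugate into the unipotent radical of a Borel subgroup containing $T_n$. The Lie algebra of that radical is spanned by $T_n$-homogeneous LNDs. A $T_n$-homogeneous derivation has the form $x^m\sum_i a_ix_i\,\partial/\partial x_i$. If it is an LND, then some $m_i$ equals $-1$, so it is $h\,\partial/\partial x_i$ with $h$ free of $x_i$. It is regular by Lemma~\ref{pair.lem}, applied to $\partial/\partial x_j$ and $\partial/\partial x_i$ for some $j\neq i$. Hence $D$ is regular.
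\end{proof}

\subsection{Proof of the second part of the Main Theorem}

Write $A=\CC[x,y,z,w_1,\dots,w_m]$ with $m=n-3\geq0$, and put
\begin{gather*}
F=xy-z^{19},\qquad \sigma=F\prod_{i=1}^m w_i^{\,i+1},\qquad q=\prod_{i=1}^6(\sigma-2^i),\\
s=qz+y,\qquad u=q^{19}x+\sum_{i=0}^{18}s^i(qz)^{18-i}.
\end{gather*}
We have not tried to minimize the degrees. These polynomials satisfy
\begin{equation}\label{rel.eq}
uy=s^{19}+q^{19}F\qquad\text{and}\qquad u\equiv s^{18}\pmod q .
\end{equation}
Let
\[
B=\CC[F,w_1,\dots,w_m,u],\quad K=\CC(F,w_1,\dots,w_m),\quad L=K(u),\quad t=\frac{s}{qu}.
\]
Solving successively for $y$, $z$ and $x$ gives $A[1/qu]=B[1/qu][t]$. So $B$ is a polynomial ring in $n-1$ variables. The element $qu$ is the product of the seven primes $u$ and $\sigma-2^i$ of $B$.

Let $\omega$ be the standard volume form and $\eta=dF\wedge dw_1\wedge\dots\wedge dw_m$. By \eqref{rel.eq}, we have $\eta\wedge du\wedge ds=-(u/y)\,\eta\wedge dy\wedge ds=\pm qu\,\omega$. Hence $D:=\partial/\partial t$ satisfies
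\begin{equation}\label{jac.eq}
(Df)\,\omega=\pm\,\eta\wedge du\wedge df .
\end{equation}
So $D$ preserves $A$ and is an LND of $A$.

\begin{lem}\label{div.lem}
Let $p\in B$ be a prime factor of $qu$, and extend the $p$-adic absolute value of $L$ to an algebraic closure $\bar L$.
\begin{enumerate}
\item There are $B$-algebra homomorphisms $\xi_i\colon A\to\bar L$ with $|\xi_i(f)|\leq1$ for all $f\in A$ and $|\xi_i(s)-\xi_j(s)|=1$ for $i\neq j$. There are $19$ of them if $p=u$, and $18$ otherwise.
\item $\ker D=B$.
\item Let $f\in A$ and $\ell=\deg_Df>0$. Let $I\in B$ be a $\QQ$-linear combination of products $D^{k_1}f\cdots D^{k_r}f$, with $r$ and $j=k_1+\dots+k_r$ fixed. Then $\ord_pI\geq j-r\ell/18$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We need integral values of $x,y,z$ that solve the equations defining $F$ and $u$. For $p=u$, take $y=0$, $z^{19}=-F$ and $x=(u-19(qz)^{18})/q^{19}$; then $s=qz$. For $p\mid q$, take $z=0$ and $x=F/y$, where $y^{19}-uy+q^{19}F=0$; then $s=y$. The equation for $y$ reduces to $y(y^{18}-u)=0$, so it has $18$ solutions that are units with distinct residues.

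(2) We have $\ker D=A\cap B[1/qu]$. By (1), its elements are integral at every prime factor of $qu$.

(3) Put $\varrho=|p|^{-1}$. The points $t_i=\xi_i(s)/qu$ have mutual distance $\varrho$, so the open discs of radius $\varrho$ around them are disjoint. One of these discs, with centre $t_i$ say, contains at most $\ell/18$ roots of $f\in L[t]$. Write $f=a\prod_\alpha(t-\alpha)$. For $\rho>0$, the Gauss norm at $t_i$ is
\[
\|f\|_\rho=\max_k|\xi_i(D^kf)|\,\rho^k=|a|\prod_\alpha\max(\rho,|\alpha-t_i|).
\]
The first expression gives $\|f\|_1\leq1$. The second then gives $\|f\|_\varrho\leq\varrho^{\ell/18}$. So $|\xi_i(D^kf)|\leq\varrho^{\ell/18-k}$ for all $k$, and $|I|=|\xi_i(I)|\leq\varrho^{r\ell/18-j}$.
\end{proof}

Let $\NNN=\{g\in\GGG_n\mid gB=B\}$ and $\RRR=\exp(BD)$. Let $S$ be the group of diagonal automorphisms
\[
(x,y,z,w_1,\dots,w_m)\mapsto(a^{18}x,ay,az,b_1w_1,\dots,b_mw_m),\qquad a^{19}\prod_i b_i^{\,i+1}=1 .
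\]
It has dimension $n-3$. It fixes $\sigma$ and multiplies $F,s,u,t$ by $a^{19},a,a^{18},a^{-17}$ respectively.

\begin{lem}\label{norm.lem}
$\NNN=S\ltimes\RRR$.
\end{lem}

\begin{proof}
Only the inclusion $\NNN\subseteq S\RRR$ needs proof. Let $g\in\NNN$. The automorphisms $g$ and $g|_B$ have constant Jacobians, so $gDg^{-1}\in\CC^*D$ by \eqref{jac.eq}. Lemma~\ref{div.lem}(3) with $\ell=r=j=1$ gives $B\cap D(A)=quB$. Hence $g$ permutes the seven prime factors of $qu$ up to scalars.

Two of these primes are comaximal exactly when neither is $u$. So $gu=cu$ with $c\in\CC^*$, and $g\sigma$ is an affine function of $\sigma$. The set $\{2,4,\dots,64\}$ has no non-trivial affine symmetry, so $g\sigma=\sigma$. The factors of $\sigma$ have distinct multiplicities, so $gF=\lambda F$ and $gw_i=b_iw_i$ for scalars with $\lambda\prod b_i^{i+1}=1$. Finally $D(gs)\in\CC^*qu$, so $gs=as+\beta$ with $a\in\CC^*$ and $\beta\in B$.

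Apply $g$ to \eqref{rel.eq} and consider the following polynomials in $B[Z]$:
\[
(aZ+\beta)^{19}+\lambda q^{19}F-a^{19}(Z^{19}+q^{19}F),\qquad
(aZ+\beta)^{18}-cu-a^{18}(Z^{18}-u).
\]
Their values at $Z=s$ lie in $uA$ and $qA$ respectively. Their degrees are less than $19$ and $18$. By Lemma~\ref{div.lem}(1), the first polynomial vanishes modulo $u$, and the second modulo every prime factor of $q$. Thus $\beta\in quB$, $\lambda=a^{19}$ and $c=a^{18}$. After composing $g$ with an element of $\RRR$ we have $\beta=0$. Then $g$ agrees with an element of $S$ on $B[s]$, and hence on $A$.
\end{proof}

Now we work at $u=\infty$. Let $\nu$ be the unique extension of $\deg_u$ to an algebraic closure of $K((1/u))$; thus $-\nu$ is a valuation. A \emph{cluster} is a coset of the additive subgroup $\{\nu<0\}$. Let $f\in A$ with $\ell=\deg_Df>0$. A cluster is \emph{dominant} for $f$ if it contains more than $2\ell/3$ of the $\ell$ roots of $f\in L[t]$, counted with multiplicity. The next estimate is the main step.

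\begin{prop}\label{key.prop}
If $f\in A\setminus B$ has no dominant cluster, then $\deg_{D'}f\geq2\deg_Df$ for every LND $D'$ that is not equivalent to $D$.
\end{prop}

\begin{proof}
Write $f=\sum_i f_it^i=f_\ell\prod_i(t-\alpha_i)$ and consider the resultant
\[
\operatorname{Res}_t\bigl(f(t),f(t+\tau)\bigr)
=f_\ell^{2\ell}\prod_{i,i'}(\tau+\alpha_i-\alpha_{i'})=\sum_{k=0}^{\ell^2}I_k\tau^k .
\]
Each $I_k$ is a universal polynomial in $f_0,\dots,f_\ell$, homogeneous of degree $2\ell$. Rescaling $t$ shows that the indices in each of its monomials add up to $\ell^2+k$. It is unchanged by translations of $t$, so we may replace each $f_i$ by $D^if/i!$. Therefore $I_k\in A\cap L=B$, and $I_k$ has the form required in Lemma~\ref{div.lem}(3), with $r=2\ell$ and $j=\ell^2+k$.

The same lemma gives $\deg_uf_\ell\geq\ord_uf_\ell\geq17\ell/18$. By assumption, at most $2\ell^2/3$ ordered pairs of roots lie in a common cluster. Extend $\nu$ to polynomials in $\tau$ as the Gauss degree with $\nu(\tau)=-1$. Then
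\[
\max_k(\deg_uI_k-k)=2\ell\deg_uf_\ell+\sum_{i,i'}\max\bigl(-1,\nu(\alpha_i-\alpha_{i'})\bigr)
\geq\tfrac{17}{9}\ell^2-\tfrac23\ell^2=\tfrac{11}{9}\ell^2 .
\]
Fix $k$ attaining the maximum, and put $j=\ell^2+k$ and $e=\deg_uI_k$. Using Lemma~\ref{div.lem}(3) at the prime factors of $q$, we obtain $J\in B$ and an integer $c$ with
\begin{equation}\label{num.eq}
e-j\geq\tfrac29\ell^2,\qquad I_k=q^cJ,\qquad c\geq j-\tfrac19\ell^2\geq\tfrac89 j .
\end{equation}

Let $\delta=\deg_{D'}$, and embed $A$ in $L'[t']$, where $L'=\Frac(\ker D')$ and $D't'=1$. Grade the differential forms of $L'[t']$ over $\CC$ by giving $t'$ and $dt'$ degree one and the forms of $L'$ degree zero. For a non-zero form $\alpha$, let $\delta(\alpha)\geq0$ be its top degree. For forms $\alpha,\alpha'$ and $h\in A$ we have
\[
\delta(h\alpha)=\delta(h)+\delta(\alpha),\qquad
\delta(\alpha\wedge\alpha')\leq\delta(\alpha)+\delta(\alpha'),\qquad
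\delta(dh)\leq\delta(h).
\]
In particular $\delta(\eta)\leq\delta(F)+\sum_i\delta(w_i)\leq\delta(\sigma)$.

Put $\kappa=\delta(\eta\wedge du)$. By \eqref{jac.eq}, $\delta(Dh)\leq\delta(h)+\kappa$ for $h\in A$. Hence
\[
6c\,\delta(\sigma)+\delta(J)=\delta(I_k)\leq2\ell\,\delta(f)+j\kappa .
\]
For $h\in B$ we have $\eta\wedge dh=(\partial_uh)\,\eta\wedge du$, so $\delta(\partial_uh)\leq\delta(h)+\delta(\sigma)-\kappa$. As $e>j$, the polynomial $\partial_u^jJ$ is non-zero, and
\[
\delta(\partial_u^jJ)\leq\delta(J)+j\,\delta(\sigma)-j\kappa .
\]
Adding the last two displayed inequalities eliminates $\kappa$:
\begin{equation}\label{main.eq}
2\ell\,\delta(f)\geq(6c-j)\,\delta(\sigma)+\delta(\partial_u^jJ).
\end{equation}
By \eqref{num.eq}, $6c-j\geq13j/3\geq4\ell^2$. This settles the case $\delta(\sigma)\geq1$.

If $\delta(\sigma)=0$, then $K\subseteq L'$. Moreover $\delta(u)>0$, since $\ker D'\neq B$. By \eqref{rel.eq}, the element $s/q$ is a root of $Z^{19}+F$ in every residue field of $L'[t']/(u)$. This polynomial is irreducible over $L'$, because $19$ is prime and $-F$ is not a $19$th power in $\Frac A$. So $\delta(u)\geq19$. Consequently
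\[
\delta(\partial_u^jJ)=(e-j)\,\delta(u)\geq\tfrac{38}{9}\ell^2\geq4\ell^2,
\]
and \eqref{main.eq} again gives $\delta(f)\geq2\ell$.
\end{proof}

The following lemma will turn this estimate into a splitting.

\begin{lem}\label{tree.lem}
Let a group $G$ act on a non-empty set $\Omega$, let $C\subseteq N\subseteq G$ be subgroups with $[N:C]\geq3$, and let $\pi\colon\Omega\to N/C$ be $N$-equivariant. For $\gamma=gN$ put $\pi_\gamma(f)=g\pi(g^{-1}f)\in\gamma/C$. Assume:
\begin{enumerate}
\item[(i)] for distinct $\beta,\gamma\in G/N$ there are $\beta[\gamma]\in\beta/C$ and $\gamma[\beta]\in\gamma/C$ such that every $f\in\Omega$ satisfies $\pi_\beta(f)=\beta[\gamma]$ or $\pi_\gamma(f)=\gamma[\beta]$;
\item[(ii)] for $f,f'\in\Omega$, only finitely many $\gamma$ satisfy $\pi_\gamma(f)\neq\pi_\gamma(f')$.
\end{enumerate}
Then $G=H*_CN$ for some subgroup $H\supseteq C$.
\end{lem}

\begin{proof}
Each $\pi_\gamma$ maps onto $\gamma/C$, so it takes at least three values. It follows that the elements in (i) are unique, and hence depend equivariantly on $(\beta,\gamma)$. For distinct $\alpha,\beta,\gamma$ we have
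\begin{equation}\label{tri.eq}
\alpha[\beta]\neq\alpha[\gamma]\ \Longrightarrow\ \beta[\alpha]=\beta[\gamma].
\end{equation}
To see this, choose $f$ with $\pi_\gamma(f)\notin\{\gamma[\alpha],\gamma[\beta]\}$. Then $\pi_\beta(f)=\beta[\gamma]$. Also $\pi_\alpha(f)=\alpha[\gamma]\neq\alpha[\beta]$, which forces $\pi_\beta(f)=\beta[\alpha]$.

For $e\in\gamma/C$ define a function $o_e\colon G/N\to G/C$ by $o_e(\gamma)=e$ and $o_e(\alpha)=\alpha[\gamma]$ for $\alpha\neq\gamma$. Consider the bipartite graph whose vertices are the cosets $\gamma$ and the functions $o_e$, and in which $e\in\gamma/C$ is an edge from $\gamma$ to $o_e$. It has no multiple edges, and $G$ acts on it with edge set $G/C$. By \cite[I.4.1]{Se} it suffices to show that it is a tree.

Suppose that $\gamma_0,o_1,\gamma_1,\dots,o_k,\gamma_k=\gamma_0$ is a cycle. For $0<i<k$, the condition $o_i\neq o_{i+1}$ means $\gamma_i[\gamma_{i-1}]\neq\gamma_i[\gamma_{i+1}]$. If $\pi_{\gamma_0}(f)\neq\gamma_0[\gamma_1]$, then (i) gives inductively $\pi_{\gamma_i}(f)=\gamma_i[\gamma_{i-1}]$ for $1\leq i\leq k$. So $\pi_{\gamma_0}$ takes at most two values, a contradiction.

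For $\beta\neq\gamma$ let $I(\beta,\gamma)=\{\alpha\neq\beta,\gamma\mid\alpha[\beta]\neq\alpha[\gamma]\}$. If $\pi_\beta(f_1)\neq\pi_\beta(f_2)$, then $\alpha[\beta]\in\{\pi_\alpha(f_1),\pi_\alpha(f_2)\}$ for all $\alpha\neq\beta$. The same holds for $\gamma$, so $I(\beta,\gamma)$ is finite by (ii). We connect $\beta$ to $\gamma$ by induction on its size.

If $I(\beta,\gamma)$ is empty, then $o_{\beta[\gamma]}=o_{\gamma[\beta]}$ is a common neighbour. Otherwise pick $\alpha\in I(\beta,\gamma)$. For $\alpha'\in I(\beta,\alpha)$, \eqref{tri.eq} gives $\alpha[\alpha']=\alpha[\beta]\neq\alpha[\gamma]$. So $\alpha'\neq\gamma$, and \eqref{tri.eq} gives $\alpha'[\gamma]=\alpha'[\alpha]\neq\alpha'[\beta]$. Thus $I(\beta,\alpha)\subseteq I(\beta,\gamma)\setminus\{\alpha\}$, and likewise for $I(\gamma,\alpha)$. By induction, both $\beta$ and $\gamma$ are connected to $\alpha$.
\end{proof}

\begin{prop}\label{split.prop}
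We have $\GGG_n=\HHH*_S\NNN$ for some subgroup $\HHH$. Moreover, $\TG_n\subseteq g\HHH g^{-1}$ for some $g\in\GGG_n$ that normalizes $S$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of products $f=x_1\cdots x_n$, where $(x_1,\dots,x_n)$ runs through all coordinate systems of $A$. For $\gamma=g\NNN$ put $\ell_\gamma=\deg_{gDg^{-1}}$. This function is positive on $\Omega$, and distinct cosets give inequivalent LNDs.

\emph{The map $\pi$.} Let $f=x_1\cdots x_n\in\Omega$. Some $\partial/\partial x_i$ is inequivalent to $D$, and $f$ has degree one for it. By Proposition~\ref{key.prop}, $f$ has a dominant cluster. This cluster is unique, so it is stable under the Galois group of $K((1/u))$. The mean of the roots in it therefore lies in $K((1/u))$. The polynomial part $\varphi(f)$ of this mean is the unique element of $K[u]$ in the dominant cluster.

Let $\pr\colon K[u]\to B$ be the $\CC$-linear projection that takes polynomial parts of the coefficients successively in $w_m,\dots,w_1,F$. It commutes with rescalings of the variables, and hence with $\NNN$ by Lemma~\ref{norm.lem}. The group $\RRR$ permutes the lines $\CC(t-\beta)$, $\beta\in B$, simply transitively, and $S$ fixes the line $\CC t$. So these lines form the $\NNN$-set $\NNN/S$. Put
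\[
\pi(f)=\CC\,(t-\pr\varphi(f)).
\]
An element $g\in\NNN$ preserves $K$ and $\nu$, and $gt=at+h$ with $a\in\CC^*$, $h\in B$. Thus $\varphi(gf)=(g\varphi(f)-h)/a$, and $\pi$ is equivariant.

\emph{The hypotheses of Lemma~\ref{tree.lem}.} For $\beta\neq\gamma$ and $f,f'\in\Omega$ we claim:
\begin{equation}\label{sep.eq}
\pi_\beta(f)\neq\pi_\beta(f')\ \Longrightarrow\
\ell_\gamma(f)\geq2\ell_\beta(f)\ \text{ or }\ \ell_\gamma(f')\geq2\ell_\beta(f').
\end{equation}
We may assume $\beta=\NNN$. Let $\ell,\ell'$ be the $D$-degrees of $f,f'$. Their dominant clusters differ. So every cluster contains at most $\ell\ell'+\ell\ell'/3$ of the $2\ell\ell'$ roots of $f^{\ell'}f'^{\,\ell}$. Proposition~\ref{key.prop} gives $\ell'\ell_\gamma(f)+\ell\,\ell_\gamma(f')\geq4\ell\ell'$, which proves \eqref{sep.eq}.

By \eqref{sep.eq}, $\pi_\beta$ is constant on $\{\ell_\gamma<2\ell_\beta\}$ and $\pi_\gamma$ is constant on $\{\ell_\beta<2\ell_\gamma\}$. These two sets cover $\Omega$, so (i) holds.

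Now fix $f,f'$. Each is a polynomial in the factors of the other. So the ratios $\ell_\gamma(f)/\ell_\gamma(f')$ lie in a compact subinterval of $(0,\infty)$ independent of $\gamma$. Suppose that $\beta\neq\gamma$ and that both $\pi_\beta$ and $\pi_\gamma$ separate $f$ from $f'$. By \eqref{sep.eq}, one of the numbers $\ell_\gamma(f)/\ell_\beta(f)$ and $\ell_\gamma(f')/\ell_\beta(f')$ is at least $2$, and the other is at most $1/2$. So the ratios belonging to $\beta$ and $\gamma$ differ by a factor of at least $4$. This proves (ii), and we obtain $\GGG_n=\HHH*_S\NNN$.

\emph{The tame group.} Consider the tree of this amalgam. A non-trivial translation of $\AA^n$ has roots of all orders, so its translation length on the tree is zero. It is not conjugate into $S$, so it fixes no edge. Hence it fixes exactly one vertex $v$. Since translations commute, $v$ is the same for all of them.

The affine group normalizes the translations, and an elementary automorphism commutes with a non-trivial translation. So $\TG_n$ fixes $v$. As $\NNN$ is solvable and $\TG_n$ is not, the stabilizer of $v$ is conjugate to $\HHH$. The group $S\subseteq\TG_n$ fixes $v$ and the base edge $e_0$, so it fixes some edge $ge_0$ at $v$. Then $S\subseteq gSg^{-1}$, and these isomorphic algebraic groups must be equal. The stabilizer of $v$ is $g\HHH g^{-1}$.
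\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
The weight decomposition of $BD$ under $S$ gives $\RRR=\RRR^S\times\RRR'$, where $\RRR'$ corresponds to the non-trivial weights. The polynomial $h=(u\sigma/F)^{17}\in B$ has the same $S$-weight as $t$. So $\RRR^S$ contains $\exp(\CC[\sigma]hD)$. It is therefore a commutative unipotent ind-subgroup of infinite dimension.

Let $\alpha$ be any abstract automorphism of $\RRR^S$. Then $\alpha\times\id_{\RRR'}$ commutes with the action of $S$, so it extends to an automorphism of $\NNN$ that is the identity on $S$. By Proposition~\ref{split.prop}, it extends further to an automorphism of $\GGG_n$ that is the identity on $\HHH$. Conjugating by the element $g$ of that proposition gives the first claim, with $\VVV=g\RRR^Sg^{-1}$ and $T$ the identity component of $S$.

Let $U\simeq\CC^+$ be an algebraic subgroup of $\VVV$, and let $U'\subset U$ be a $\QQ$-hyperplane. As $\QQ$-subspaces of $\VVV$, both $U$ and $U'$ have dimension and codimension $2^{\aleph_0}$. So some automorphism of $\VVV$ maps $U$ onto $U'$. Every closed subvariety contained in $U'$ is a proper closed subset of $U$, hence finite. Since $U'$ is uncountable, it is not an ind-subgroup.
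\end{proof}

\subsection{Proof of the Application}

Let $n=3$, and let $\theta$ fix $\TG_3$ pointwise.

\begin{prop}\label{rank.prop}
Every LND of $A$ whose kernel contains a coordinate is regular.
\end{prop}

\begin{proof}
After conjugation, the LND is $hE$ with $E$ irreducible and $Ez=0$. Put $K=\CC(z)$. By \name{Rentschler}'s theorem, $E$ is a $K^*$-multiple of the Jacobian derivation $\Delta_P=P_x\partial_y-P_y\partial_x$ for a variable $P$ of $K[x,y]$.

All automorphisms of $K[x,y]$ are tame, by the theorem of \name{Jung} and \name{van der Kulk} \cite[Chapter~4]{Fr}. So there is a chain $x=P_0,P_1,\dots,P_r=P$ with $r\geq1$ and $K[P_{i-1},P_i]=K[x,y]$. Choose $E_i\in K^*\Delta_{P_i}$ preserving $A$, with $E_0=\partial_y$ and $E_r=E$. Consecutive $E_i$ are commuting inequivalent LNDs, and $E_0$ is regular. Lemma~\ref{pair.lem}(2) shows inductively that all $E_i$, and finally $hE$, are regular.
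\end{proof}

\begin{proof}[Proof of the Application]
Every $\CC^*$-action on $\AA^3$ is linearizable \cite{KKMR}. So every torus in $\GGG_3$ is regular, by Lemma~\ref{basic.lem}. If $H$ is not unipotent, it is generated by a non-trivial maximal torus and by unipotent subgroups normalized by this torus. Then $H$ is regular by part (1) of the Main Theorem.

Let $H\neq1$ be unipotent, and let $E\neq0$ be central in $\Lie H$. Suppose first that $\Lie H$ contains an LND inequivalent to $E$. Then such LNDs $D$ span $\Lie H$. For each of them we have $\ker D\cap\ker E=\CC[f]$ for some $f$. Choose $P\in\ker E$ and $Q\in\ker D$ such that $DP$ and $EQ$ are non-zero elements of $\CC[f]$, and let $c$ be their product. Then $A[1/c]=\CC[f][1/c][P,Q]$. So the general fibre of $f$ is $\AA^2$, and \name{Kaliman}'s theorem \cite{Ka} says that such an $f$ is a coordinate. By Proposition~\ref{rank.prop}, $D$ is regular. Hence $H$ is regular.

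Otherwise $H$ consists of modifications for a single irreducible LND. If its kernel contains a coordinate, then $H$ is regular by Proposition~\ref{rank.prop}. That exceptions occur follows from part (2) of the Main Theorem.
\end{proof}

\end{document}
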